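# Thurston's theorem in infinite degree: meromorphic, finite type and subhyperbolic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a postsingularly finite Thurston map of infinite degree is realized by a holomorphic map if and only if it has no Thurston obstruction. This holds for all transcendental meromorphic maps and, more generally, for finite type maps on arbitrary open subsets of the sphere. We prove the same criterion for hyperbolic and subhyperbolic transcendental maps, which may have infinite singular orbits and infinitely many singular values. Both results follow from one fixed point theorem for partial self-coverings of Riemann surfaces.

## 1. Introduction

### 1.1. Previous results

Thurston's theorem [DH] says that a postcritically finite branched covering of the sphere with hyperbolic orbifold is equivalent to a rational map exactly when it has no Thurston obstruction. Cui–Tan [CT] and Zhang–Jiang [ZJ] extended it to subhyperbolic rational maps.

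In infinite degree, Hubbard–Schleicher–Shishikura [HSS] treated exponential maps, and Shemyakov [Sh] treated further families of entire maps. The strongest result so far is due to van Strien [vS]: a postsingularly finite *entire* Thurston map is realized if and only if it has no Levy cycle.

For maps that are not entire, the known results are partial.

- Prochorov [P1] settled a class of maps with four postsingular points and at most three singular values. In [P2] he determined when a realized map stays realized after marked points are added.
- Schleicher and Shemyakov [Sch] announced the criterion for compositions of structurally finite maps and rational maps.
- Chen–Jiang–Keen [CJK] gave a bounded geometry criterion in certain explicit families.

For transcendental maps with attracted infinite singular orbits, I know of results only in particular families, such as the sine family [Zh].

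### 1.2. New results

All homeomorphisms preserve orientation. Suppose that $f$ is a covering over a surface $R$ and that $f^{-1}(R)\subset R$. A simple closed curve in $R$ is *essential* if it bounds neither a disc nor a once-punctured disc. A *multicurve* is a finite set of disjoint, pairwise nonhomotopic essential curves. A *lift* of a curve is a compact component of its preimage. For a multicurve $\Gamma$ put
$$M_\Gamma(\alpha,\beta)=\sum_{\delta}\frac1{\deg(f:\delta\to\beta)}\qquad(\alpha,\beta\in\Gamma),$$
where $\delta$ runs over the lifts of $\beta$ homotopic to $\alpha$ in $R$. In the settings below these sums are finite by the Grötzsch inequality. We call $\Gamma$ a *Thurston obstruction* if $M_\Gamma$ has spectral radius at least $1$.

Requiring obstructions to be invariant gives the same criterion. Indeed, every obstruction contains an irreducible one, whose iterated essential lifts form an increasing sequence of multicurves.

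Let $\Omega\subset S^2$ be open, let $f:\Omega\to S^2$, and let $P\subset S^2$ be finite with $|P|\ge3$. We call $(f,P)$ a *Thurston map of infinite degree* if:

1. $f(P\cap\Omega)\subset P$, and $f$ is a covering of infinite degree over $S^2\setminus P$;
2. $\phi f\psi^{-1}$ is holomorphic and nowhere locally constant, for some homeomorphisms $\phi,\psi:S^2\to\widehat{\mathbb C}$.

Condition 2 has no dynamical content. For $\Omega=\mathbb R^2$ it is the usual assumption of parabolic type. The map is *realized* if $\phi$ and $\psi$ can be chosen isotopic relative to $P$.

**Theorem A.** *A Thurston map $(f,P)$ of infinite degree is realized if and only if it has no Thurston obstruction in $S^2\setminus P$. If $S^2\setminus\Omega$ is countable, the realization is unique up to Möbius conjugacy.*

This covers transcendental meromorphic functions, transcendental self-maps of $\mathbb C^*$, and Epstein's finite type maps [Ep] of infinite degree on subsets of the sphere. There is no orbifold hypothesis. For entire maps an obstruction forces a Levy cycle [Sh], [vS], so we recover van Strien's theorem for transcendental maps.

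**Theorem B.** *Let $\Omega\subset\widehat{\mathbb C}$ be open and $f:\Omega\to\widehat{\mathbb C}$ quasiregular. Let $D\subset\Omega$ be a compact, possibly disconnected subsurface with nonempty analytic boundary, and let $P\subset\widehat{\mathbb C}\setminus D$ be finite. Assume that:*

- *$f$ is holomorphic in $\operatorname{int}D$, and $f(D)\subset\operatorname{int}D$;*
- *$f(P\cap\Omega)\subset P\cup D$;*
- *$f$ is a covering over $R=\widehat{\mathbb C}\setminus(P\cup D)$.*

*Then $f$ has no Thurston obstruction in $R$ if and only if $\phi f\psi^{-1}$ is holomorphic for some quasiconformal homeomorphisms $\phi,\psi$ of $\widehat{\mathbb C}$ that are conformal in $\operatorname{int}D$ and isotopic relative to $P\cup D$.*

This is the transcendental version of the theorem of Cui–Tan and Zhang–Jiang. Nothing is assumed about the singular values inside $D$. Parabolic cycles and escaping singular orbits (see [Bo]) are not treated here.

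We now state the general theorem. Let $R$ be a finite disjoint union of hyperbolic Riemann surfaces. Each is the interior of a compact Riemann surface, possibly with border, minus finitely many punctures. A *partial covering* is a map $f:U\to R$ such that:

- $U\subset R$ is open and avoids a neighbourhood of the border;
- $f$ maps each component of $U$ onto a component of $R$ as a covering;
- $f$ is locally $K$-quasiconformal, for a single $K$.

We call $f$ *classical* if there is a cycle of borderless components on which $f$ is defined outside a finite set and extends to finite branched coverings of the compactifications. For connected $R$, this is the finite degree setting of Thurston's theorem and of the Nielsen–Thurston classification.

Fix a Beltrami coefficient $\omega$ on $R\setminus U$. For a Beltrami coefficient $\mu$ on $R$ define
$$\sigma\mu=f^*\mu\ \text{ on }U,\qquad \sigma\mu=\omega\ \text{ on }R\setminus U .$$
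By Lemma 2.1 this induces a self-map $\sigma$ of $\operatorname{Teich}(R)$.

**Theorem C.** *Let $f$ be a nonclassical partial covering of $R$.*

1. *The map $\sigma$ has a fixed point if and only if $f$ has no Thurston obstruction.*
2. *A fixed point is unique. If $R$ has no border, it attracts every orbit.*
3. *If $R$ is connected and borderless and $f$ has an obstruction, then the projection of every orbit to moduli space tends to infinity.*

Part 3 shows that an orbit converges whenever its projection to moduli space does. This was listed as unknown for transcendental maps in [P2, §1.2].

### 1.3. Method and credit

We start from van Strien's strategy. His Wolff–Denjoy estimate and his limiting density are reproved in §4 in the generality we need. The argument that follows a cylinder in time and the pigeonhole argument producing a Levy cycle, both used in §5, are also his. The other steps in [vS] use features of entire maps: lifts bound properly mapped discs, and these discs can be capped to polynomials.

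Three new steps replace them and give the extension to Theorem B.

- Integrability of the density on the *source* produces a sheet of definite mass. It yields a finite cover of a subsurface whose boundary degrees are bounded in terms of $R$ alone (§5).
- Over vertical cylinders the density is locally constant, which bounds the powers of a Thurston matrix from below (§6).
- Composing with an auxiliary infinite covering reduces the bordered case to the borderless one (§7).

Geometric limits of coverings with quadratic differentials go back to McMullen [Mc]. The arguments in §3 adapt those of [DH].

## 2. Preliminaries

Write $R_\mu$ for $R$ with the conformal structure $\mu$. Two coefficients define the same point of $\operatorname{Teich}(R)$ if some conformal map $R_\mu\to R_\nu$ is homotopic to the identity relative to the border. The distance $d$ is half the logarithm of the least dilatation in this homotopy class.

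Let $N$ be the number of components of $R$, and put $U_k=f^{-k}(R)$. Then $f^k:U_k\to R$ is a partial covering. With a suitable fixed coefficient off $U_k$, its pullback map is $\sigma^k$.

By homotopy lifting, the classes and degrees of the lifts of a curve depend only on its class. If two curves have intersection number zero, so do any lifts of them under the same iterate.

**Lemma 2.1** (compare [EM]). *Let $h:R_\mu\to R_\nu$ be quasiconformal and homotopic to the identity relative to the border. There is a quasiconformal map $\tilde h:R_{\sigma\mu}\to R_{\sigma\nu}$, homotopic to the identity relative to $R\setminus U$, with $f\tilde h=hf$ on $U$. Almost everywhere off $U$ its derivative is the identity. Hence $\sigma$ is well defined and $1$-Lipschitz.*

*Proof.* A quasiconformal self-map of the disc fixing the boundary moves points a bounded hyperbolic distance. So the geodesic homotopy from the identity to $h$ has tracks of bounded length. Lift it through $f$, starting at the identity. It ends at a quasiconformal homeomorphism $\tilde h$ of $U$.

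Since $f$ induces $K$-quasiconformal maps of universal covers, the lifted tracks have bounded diameter in the hyperbolic metric of $U$. For $p\notin U$ this metric dominates the complete hyperbolic metric of $R\setminus\{p\}$. Hence tracks that come near $p$ stay near $p$, and the homotopy, $\tilde h$ and $\tilde h^{-1}$ extend continuously by the identity.

By Rickman's lemma [Ri], a homeomorphism that is quasiconformal on an open set and equal to the identity elsewhere is quasiconformal. Its derivative is the identity almost everywhere off that set. ∎

**Lemma 2.2.**

(a) *Suppose that a component $V$ of $U_k$ covers a borderless component of $R$ with finite degree. Then $V$ is a borderless component of $R$ minus a finite set. If $k=N$, then $f$ is classical.*

(b) *Let $\Delta$ be a disc or once-punctured disc, and let $\alpha$ be a lift of $\partial\Delta$ under $f^k$. The component of $f^{-k}(\Delta)$ adjacent to $\alpha$ is, after adding at most one point, a disc or once-punctured disc in $R$ with boundary $\alpha$. In particular, essential lifts have essential images.*

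*Proof.* (a) Punctures are quasiconformally invariant, so $V$ is conformally a compact surface minus a finite set. The inclusion $V\to R$ extends over these points, which gives the first claim. If $k=N$, that claim applies to each of $V,f(V),\dots,f^N(V)$. Two of them lie in the same component of $R$, giving the required cycle.

(b) This component is a connected finite cover of $\Delta$, so it is a disc or a punctured disc. A puncture is removable for its embedding in the compactification of $R$. ∎

### Standard facts

Let $X$ be borderless. A measured foliation on $X$ consists of one, possibly zero, on each component. Intersection number $i$ and extremal length are summed over components. The following facts pass directly from connected surfaces to $X$.

**(E1)** [HM], [Ke]. For $x\in\operatorname{Teich}(X)$, each measured foliation $F$ is the vertical foliation $|\operatorname{Re}\sqrt q|$ of a unique integrable holomorphic quadratic differential $q$, and $\operatorname{Ext}_xF=\|q\|:=\int|q|$. The function $\operatorname{Ext}_x$ is continuous, proper and homogeneous of degree two. For an essential curve $\alpha$, the number $1/\operatorname{Ext}_x\alpha$ is the supremum of the moduli of annuli with core $\alpha$.

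**(E2)** [GM]. $\operatorname{Ext}_xF=\sup_{F'\neq0} i(F,F')^2/\operatorname{Ext}_xF'$. On a connected surface it suffices to let $F'$ run over simple closed curves.

**(E3)** [Ke]. $e^{2d(x,y)}=\max_{F\ne0}\operatorname{Ext}_yF/\operatorname{Ext}_xF$.

**(E4)** (Ergodic decomposition; see [Wa].) Every measured foliation is a finite sum of indecomposable ones. Up to scaling, a family of indecomposable foliations with pairwise zero intersection is finite. Such foliations can be added, and intersection number is additive on their sums.

Let $q\neq0$ be an integrable holomorphic quadratic differential on a component, with vertical foliation $G$ and horizontal foliation $H$.

**(F1)** [St]. A simple closed regular $q$-geodesic $\alpha$ is essential and realizes $i(G,\alpha)$. It lies in a maximal open flat cylinder, the only one in its class. Two such geodesics that cross have positive intersection number. The vertical cylinders correspond to the closed curve components of $G$, and their widths are the weights.

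**(F2)** [DLR, proof of Lemma 9]. The infimal $q$-length of an essential class satisfies $\ell_q(\alpha)\le i(G,\alpha)+i(H,\alpha)$, because its geodesic representative realizes both intersection numbers.

## 3. Necessity and uniqueness

Suppose that $\Gamma$ is an obstruction. Restrict it to the support of a nonnegative left Perron eigenvector. This gives numbers $u_\alpha>0$ with
$$\sum_\alpha u_\alpha M_\Gamma(\alpha,\beta)\ge u_\beta\qquad(\beta\in\Gamma).$$

By Jenkins's theorem ([Je], [St, §21]), each $R_\mu$ carries an integrable holomorphic quadratic differential $\varphi_\mu$ with the following properties. It is nonzero exactly on the components meeting $\Gamma$. Every curve in a class $\beta\in\Gamma$ has length at least $\sqrt{u_\beta}$. Its area is carried by disjoint flat cylinders $B_\beta$, possibly empty, of class $\beta$ and circumference $\sqrt{u_\beta}$.

Suppose that $f^k:(U_k,\mu')\to R_\mu$ is holomorphic. Let $A$ run over the annular components of the sets $f^{-k}(B_\beta)$ whose class $\alpha(A)$ is in $\Gamma$. Moduli are divided by covering degrees, and the matrix of $f^k$ dominates $M_\Gamma^k$. The length–area inequality therefore gives
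$$\|\varphi_{\mu'}\|\ \ge\ \sum_A\int_A|\varphi_{\mu'}|\ \ge\ \sum_Au_{\alpha(A)}\operatorname{Mod}A\ \ge\ \sum_\beta u_\beta\operatorname{Mod}B_\beta=\|\varphi_\mu\|.\tag{1}$$

**Proposition 3.1.** *A holomorphic nonclassical partial covering has no Thurston obstruction.*

*Proof.* Otherwise apply (1) with $\mu=\mu'=0$ and $k=N$, and write $\varphi=\varphi_0$. Equality holds throughout. The annuli $A$ carry all the area and avoid a neighbourhood of the border. Hence the components meeting $\Gamma$ are borderless.

Equality in the length–area inequality makes $|\varphi/(f^N)^*\varphi|$ a positive constant on each $A$. Thus $(f^N)^*\varphi$ is a constant multiple of $\varphi$ on the component $V$ of $U_N$ containing $A$. It is then integrable on $V$, so $f^N|V$ has finite degree. This contradicts Lemma 2.2(a). ∎

If $[\mu]$ is fixed, there is a conformal map $h:R_\mu\to R_{\sigma\mu}$ homotopic to the identity. Then $fh$ is a holomorphic partial covering of $R_\mu$ with the same matrices as $f$. This proves necessity in Theorem C(1).

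**Proposition 3.2.** *Let $f$ be nonclassical and $x\ne y$. If $R$ has a border, assume that $x$ and $y$ lie in the image of $\sigma$. Then $d(\sigma^{N+1}x,\sigma^{N+1}y)<d(x,y)$.*

*Proof.* On each component, the extremal map from $x$ to $y$ is unique. It is conformal or has Beltrami coefficient $\kappa\bar q/|q|$ for an integrable holomorphic $q$. Without border this is Teichmüller's theorem. With border it is Strebel's frame mapping theorem [GL], which applies because the two structures agree near the border. The same holds for the pair $\sigma^jx,\sigma^jy$.

Let $j\ge1$, and suppose that on some component $R'$ the distance from $\sigma^jx$ to $\sigma^jy$ equals $d(x,y)$. Then the lift under $f^j$ of the componentwise extremal map is extremal on $R'$. So it is a Teichmüller map of constant dilatation $e^{2d(x,y)}>1$, with some integrable differential $q'$. The lift is conformal near the border, so $R'$ is borderless.

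Let $V\subset R'$ be a component of $U_j$. It covers a component on which the distance from $x$ to $y$ equals $d(x,y)$. Comparing Beltrami coefficients shows that $(f^j)^*q/q'$ is positive almost everywhere on $V$, hence constant. Therefore $f^j|V$ has finite degree.

If the proposition fails, apply this to $\sigma x,\sigma y$ with $j=N$. We obtain a component of $U_N$ of finite degree over a component on which $\sigma x$ and $\sigma y$ have distance $d(x,y)$. By the case $j=1$ for $x,y$, the latter component is borderless. This contradicts Lemma 2.2(a). ∎

Uniqueness of the fixed point follows. Suppose now that $R$ is borderless, so that $\operatorname{Teich}(R)$ is proper. If $x_*$ is fixed, any accumulation point $y$ of an orbit satisfies $d(\sigma^{N+1}y,x_*)=d(y,x_*)$, so $y=x_*$. This proves Theorem C(2).

If some orbit is bounded, minimize $d(x,\sigma^{N+1}x)$ on its closure. By Proposition 3.2 the minimum is zero. The fixed point of $\sigma^{N+1}$ so obtained is unique, hence fixed by $\sigma$. Thus, in the borderless case, it remains to show that an unbounded orbit forces an obstruction.

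## 4. A ray and its limiting density

**Standing assumption for §§4–6.** The surface $R=X$ is borderless, $f$ is nonclassical and has no obstruction, and $\sigma$ has an unbounded orbit. We shall reach a contradiction.

**Lemma 4.1** (van Strien). *There are a measured foliation $G\ne0$ and a constant $C$ with $\operatorname{Ext}_{\sigma^kx}G\le C\operatorname{Ext}_xG$ for all $x$ and all $k\ge0$.*

*Proof.* Let $x_n=\sigma^no$ be unbounded. Choose $n_j$ such that $d_j=d(o,x_{n_j})\to\infty$ and $d(o,x_n)\le d_j$ for $n\le n_j$. By (E3), the compact sets
$$K_{j,k}=\{F:\operatorname{Ext}_{x_{n_j-k}}F\le e^{-2d_j}\}$$
lie in $\{\operatorname{Ext}_o\le1\}$, and for every $y$,
$$\max_{K_{j,k}}\operatorname{Ext}_y=e^{2d(y,x_{n_j-k})-2d_j}.$$
Pass to a subsequence along which $K_{j,k}$ has a Hausdorff limit $K_k$ for each $k$. Since $\sigma$ is $1$-Lipschitz,
$$\max_{K_0}\operatorname{Ext}_o=1,\qquad \max_{K_0}\operatorname{Ext}_{\sigma^kx}\le\max_{K_k}\operatorname{Ext}_x,\qquad K_k\subset e^{kd(o,\sigma o)}K_0 .$$

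By (E2), any two elements of $K_0$ have intersection number zero. By (E4), their indecomposable components are multiples of finitely many foliations $G_1,\dots,G_b$, each of which occurs. Normalize $\operatorname{Ext}_oG_l=1$ and put $G=\sum G_l$.

Every $F\in K_k$ has the form $\sum c_lG_l$ with $c_l\ge0$. By (E2), $c_l^2\le\operatorname{Ext}_oF\le1$, and hence $\operatorname{Ext}_xF\le\operatorname{Ext}_xG$.

Conversely, there is $\epsilon>0$ such that each $G_l$ has coefficient at least $\epsilon$ in some element of $K_0$. By (E2), for every $y$,
$$\sqrt{\operatorname{Ext}_yG}\le\sum_l\sqrt{\operatorname{Ext}_yG_l}\le\frac b\epsilon\max_{K_0}\sqrt{\operatorname{Ext}_y}.$$
Take $y=\sigma^kx$ and $C=(b/\epsilon)^2$. ∎

Let $q$ be the differential on $X$ with vertical foliation $G$, scaled so that $\|q\|=1$. Let $H$ be its horizontal foliation. In natural coordinates, where $q=(dx+i\,dy)^2$, put
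$$q_t=(e^t\,dx+ie^{-t}\,dy)^2\qquad(t\ge0).$$
Let $\mu_t$ be the conformal structure defined by $q_t$. On components where $q\equiv0$, put $\mu_t=0$. The area measure $|q_t|=|q|$ is independent of $t$.

Write $X^k_t=X_{\sigma^k\mu_t}$. Then $f^j$ is holomorphic from $U_j\subset X_t^{k+j}$ to $X^k_t$. The foliations of $q_t$ are $e^tG$ and $e^{-t}H$, and $d(X^k_t,X^k_0)\le t$. Hence
$$\operatorname{Ext}_{X^k_t}G\le Ce^{-2t},\qquad \operatorname{Ext}_{X^k_t}H\le e^{2t}\operatorname{Ext}_{X^k_0}H.\tag{2}$$
By (F2) and (E2), there are constants $C_k$ such that every essential $\alpha$ satisfies
$$\ell_{q_t}(\alpha)\le e^ti(G,\alpha)+e^{-t}i(H,\alpha)\le C_k\sqrt{\operatorname{Ext}_{X^k_t}\alpha}\qquad(t\ge0).\tag{3}$$

Now fix $k$. Let $Y=f^{-k}(\{q\neq0\})$ and $Q_t=(f^k)^*q_t$. The measure $m=|Q_t|$ on $Y$ is independent of $t$ and may be infinite. Let $r_t$ be the differential on $X^k_t$ with vertical foliation $G$, and put
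$$E_t=e^{2t}\|r_t\|\le C,\qquad F_t=e^{2t}r_t/Q_t .$$
The function $F_t$ is holomorphic on $Y\subset X^k_t$.

**Lemma 4.2** (after van Strien). *As $t\to\infty$, $F_t$ converges in $L^1(Y,m)$ to a function $\rho\ge0$. Moreover $E:=\int\rho\,dm=\lim E_t$ lies in $(0,C]$.*

*Proof.* The one-form $\operatorname{Re}\sqrt{r_t}$ is defined up to sign. On $Y$, let $a_t,b_t$ be the absolute values of its coefficients in the basis $dx,dy$ given by $Q_0$. Off $Y$ the conformal structure is almost everywhere independent of $t$. There let $c_t=|r_t|^{1/2}$, regarded as a measurable conformal metric whose squared $L^2$ norm is its area.

The triples $v_t=(a_t,b_t,c_t)$ lie in one Hilbert space, and
$$E_t=J_t(v_t),\qquad J_t(a,b,c):=\|a\|_2^2+e^{4t}\|b\|_2^2+e^{2t}\|c\|_2^2 .$$
We claim that for all $s,s',t\ge0$,
$$E_t\le J_t\big((v_s+v_{s'})/2\big).\tag{4}$$

Write $(a,b,c)$ for this midpoint. On $X^k_t$ consider the conformal metric $\lambda$ equal to $(e^{-2t}a^2+e^{2t}b^2)^{1/2}|Q_t|^{1/2}$ on $Y$ and to $c$ elsewhere. Its area is $e^{-2t}J_t(a,b,c)$. By Cauchy–Schwarz it dominates $\frac12(|\operatorname{Re}\sqrt{r_s}|+|\operatorname{Re}\sqrt{r_{s'}}|)$ almost everywhere.

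Let $A\subset X^k_t$ be an annulus with essential core $\beta$, foliated by its conformal circles. The identity maps to $X^k_s$ and $X^k_{s'}$ are quasiconformal, hence absolutely continuous on almost every circle. So almost every circle has $\lambda$-length at least $i(G,\beta)$. Therefore
$$i(G,\beta)^2\operatorname{Mod}A\le\operatorname{area}_\lambda A.$$
Take the supremum over $A$ and $\beta$ in each component and add. By (E1) and (E2) this gives (4).

For $s\ge t$, (4) gives $E_t\le J_t(v_s)\le E_s$. So $E_t$ increases to some $E\in(0,C]$. For $s,s'\ge t$, the parallelogram law and (4) give
$$\|a_s-a_{s'}\|_2^2\le J_t(v_s-v_{s'})\le4(E-E_t).$$
Thus $a_t$ converges in $L^2$ to some $a_\infty$. The inequality $E_{t-1}\le J_{t-1}(v_t)$ gives
$$(1-e^{-2})\big(e^{4t}\|b_t\|_2^2+e^{2t}\|c_t\|_2^2\big)\le E_t-E_{t-1}\to0 .$$
Finally $F_t=(a_t\pm ie^{2t}b_t)^2$. The lemma follows with $\rho=a_\infty^2$. ∎

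## 5. The density lives over the vertical cylinders

We first prove a compactness lemma. A *flat disc* is an embedded Euclidean disc of a quadratic differential, containing no zero or puncture. A *core* of a finite area hyperbolic surface is the complement of small open horoball neighbourhoods of its cusps.

**Lemma 5.1.** *Let $X_n$ be connected hyperbolic surfaces of a fixed finite type, and let $\pi_n:V_n\to X_n$ be holomorphic coverings. Let $q_n$ on $X_n$ and $r_n$ on $V_n$ be holomorphic quadratic differentials of bounded norm. Let $z_n\in V_n$. Suppose that $p_n=\pi_n(z_n)$ is the centre of a $q_n$-flat disc of fixed radius $\epsilon$, and that on its lift at $z_n$ the ratio $r_n/\pi_n^*q_n$ tends locally uniformly to a constant $c\ne0$.*

*Then, along a subsequence, the following hold.*

1. *$(X_n,p_n)$ converges geometrically to a finite area hyperbolic surface $(Z,p)$, through asymptotically isometric smooth embeddings $\iota_n$ of cores exhausting $Z$. The differentials $\iota_n^*q_n$ converge to an integrable $q_\infty\ne0$.*
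2. *There is a connected **finite** covering $\pi:\tilde Z\to Z$ with the following property. For each core $W\ni p$ and all large $n$, $\iota_n$ lifts to a diffeomorphism $\tilde\iota_n$ from $\pi^{-1}(W)$ onto a component of $\pi_n^{-1}(\iota_nW)$, and $\tilde\iota_n^*r_n\to c\,\pi^*q_\infty$ uniformly.*

*Proof.* Suppose that the hyperbolic injectivity radius at $p_n$ tends to zero along a subsequence. By the collar lemma, $p_n$ lies on the unit circle of a homotopically nontrivial annulus $\{1/T_n<|z|<T_n\}$ with $T_n\to\infty$. Every limit of $q_n$ in these coordinates is an integrable holomorphic differential on $\mathbb C^*$, hence zero. So the flat length of the unit circle tends to zero. This is impossible, because a noncontractible loop at $p_n$ must leave the flat disc.

The injectivity radius is thus bounded below, and a geometric limit exists. Bounded norms give normality, so $\iota_n^*q_n\to q_\infty$ along a subsequence. The flat disc of radius $\epsilon/2$ has fixed area and, by the Schwarz lemma, bounded hyperbolic diameter. Hence $q_\infty\neq0$.

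Let $\Pi_n\subset\pi_1(Z,p)$ consist of the classes whose images under $\iota_n$ lift to closed loops at $z_n$. Pass to a subsequence such that each element is eventually in $\Pi_n$ or eventually outside it. The elements of the first kind form a subgroup $\Pi$. Let $\pi:\tilde Z\to Z$ be the corresponding pointed covering.

A compact subset of the universal cover of $Z$ meets only finitely many of its translates. For those deck transformations, membership in $\Pi_n$ and in $\Pi$ eventually agree. Hence $\iota_n$ lifts to embeddings $\tilde\iota_n$ into $V_n$ of compact sets exhausting $\tilde Z$.

By normality, a subsequence of $\tilde\iota_n^*r_n$ converges locally uniformly to a holomorphic differential on $\tilde Z$. This limit is integrable because the $\tilde\iota_n$ are injective. It equals $c\,\pi^*q_\infty$ near the base point, and hence everywhere. Its norm is $|c|\deg\pi\,\|q_\infty\|$, so $\deg\pi<\infty$.

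Now $\pi^{-1}(W)$ is compact and connected, so $\tilde\iota_n$ embeds it for large $n$. As a map between covering spaces of $W$, it has a full component as its image. ∎

Let $\mathfrak g$ be the total genus of $X$, let $\mathfrak p$ be its number of punctures, and let $\xi$ be the largest size of a multicurve. Since $G\ne0$, we have $\xi\ge1$. Put
$$e_0=6\mathfrak g+\mathfrak p,\qquad L=\xi e_0 .$$

**Proposition 5.2.** *If $k\ge L+N$, then $\rho=0$ almost everywhere outside the preimage under $f^k$ of the vertical cylinders of $q$.*

*Proof.* Let $\nu$ be the restriction of $(f^k)_*(\rho m)$ to the complement of the vertical cylinders. It is a finite measure, absolutely continuous with respect to $|q|$. Suppose that $\nu\ne0$.

**Step 1. Some mass avoids long cylinders.** Let $\Theta_t$ be the union of the maximal $q_t$-cylinders of modulus greater than $2$. By (E1), (E2) and (F1), distinct maximal cylinders of modulus at least $2$ are disjoint and nonhomotopic. So there are at most $\xi$ of them.

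As subsets of $X$, the maximal cylinders do not depend on $t$. A cylinder $B$ whose core has translation vector $(h,v)$ at time zero has modulus
$$\frac{\operatorname{area}B}{e^{2t}h^2+e^{-2t}v^2}$$
at time $t$. This tends to zero unless $B$ is vertical.

Put $2\eta=\nu(X)/(\xi+1)$, and suppose that $\nu(X\setminus\Theta_t)<2\eta$ for all $t\ge t_0$. Then some cylinder $B$ of $\Theta_{t_0}$ has $\nu(B)>2\eta$. It is not vertical, so at some later time $t$ its modulus equals $2$. It is then disjoint from $\Theta_t$, a contradiction. Hence there are $t_n\to\infty$ with $\nu(X\setminus\Theta_{t_n})\ge2\eta$.

**Step 2. Some mass lies at centres of flat discs.** We work on the components where $q\not\equiv0$. The points within $q_t$-distance $\delta$ of a zero or puncture have area at most $\delta^2/2$ times the total cone angle, which is independent of $t$. Choose $\delta$ so that this set has $\nu$-measure less than $\eta$ for every $t$. Put $\epsilon=\delta/10$.

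Let $p$ lie outside this set. The flat exponential map $\exp_p$ is a local isometry on $\{|w|<\delta\}$. Suppose that it identifies two points $w\neq w'$ of modulus less than $\epsilon$. By analytic continuation, $\exp_p\circ T=\exp_p$ wherever both sides are defined, for a map $T(z)=\pm z+\tau$ with $Tw=w'$.

The minus sign would contradict local injectivity at $(w+w')/2$. So $p$ lies on a closed geodesic of length less than $2\epsilon$. The boundary of its maximal cylinder contains a zero or puncture, so the width of that cylinder is at least $\delta-2\epsilon$. Thus $p\in\Theta_t$.

Consequently the set $O_n$ of centres of $q_{t_n}$-flat discs of radius $\epsilon$ satisfies $\nu(O_n)\ge\eta$.

**Step 3. A sheet of definite mass.** Choose $\kappa>0$ with $\int_{\{\rho\le\kappa\}}\rho\,dm<\eta/2$. The set $S=\{\rho>\kappa\}$ is independent of $n$ and has *finite* measure. By Lemma 4.2,
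$$\int_{S\cap f^{-k}(O_n)}|F_{t_n}|\,dm\ge\eta/2-o(1).$$
So for large $n$ there is $z_n\in f^{-k}(O_n)$ with $|F_{t_n}(z_n)|\ge\eta/(4m(S))$.

On the lifted flat discs centred at $z_n$, the functions $F_{t_n}$ are holomorphic and bounded in $L^1$. A subsequence converges locally uniformly, and the limit is nonzero at the centre. Since $\rho\ge0$, we have $\int(|F_{t_n}|-\operatorname{Re}F_{t_n})\,dm\to0$. The limit is therefore real and nonnegative, hence a constant $c>0$.

Apply Lemma 5.1 to the covering $f^k$, with the differentials $q_{t_n}$ and $e^{2t_n}r_{t_n}$. Choose a core $W$ whose interior contains the base point and all zeros of $q_\infty$ in $Z$. For large $n$ put
$$\Sigma_k=\tilde\iota_n(\pi^{-1}W),\qquad\Sigma_j=f^{k-j}(\Sigma_k)\quad(0\le j\le k).$$
These are compact connected subsurfaces of $X$, depending on $n$. Each $\Sigma_j$ is a component of $f^{-j}(\iota_nW)$, and each map $f:\Sigma_{j+1}\to\Sigma_j$ is a finite covering.

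**Step 4. Each boundary curve of $\Sigma_k$ has degree at most $e_0$ under $f^k$.** These curves correspond to the punctures of $\tilde Z$. Since $q_\infty$ has at most simple poles, $\pi^*q_\infty$ has order at least $e-2\ge-1$ at a puncture of local degree $e$.

This order can be read from the winding number of the differential evaluated on the tangent vector of the boundary curve. For large $n$, uniform convergence gives $r_{t_n}$ the same winding number. If the curve bounds an unpunctured disc on the side away from $\Sigma_k$, the order is therefore the number of zeros of $r_{t_n}$ in that disc. In particular it is nonnegative.

At most $2\mathfrak g+\mathfrak p$ boundary curves remain. Indeed, at most $\mathfrak p$ complementary components are discs with punctures. Any other complementary component that is not a disc, of genus $g'$ with $b'$ boundary curves, contributes $g'+b'-1\ge b'/2$ to the genus of $X$.

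So $\pi^*q_\infty$ has at most $2\mathfrak g+\mathfrak p$ poles, all simple. Since $\Sigma_k$ embeds in $X$, the sum of all its orders is at most $4\mathfrak g-4$. Hence $e-2\le6\mathfrak g+\mathfrak p-4$, which proves the claim.

The same count shows that

$(*)$ $\Sigma_k$ is not contained in a disc or once-punctured disc of $X$.

Otherwise $\pi^*q_\infty$ would be a nonzero differential on the sphere with at most two poles, both simple.

**Step 5. The surface $\Sigma_L$ has an essential boundary curve.** Suppose instead that each of its boundary curves bounds a disc or once-punctured disc. By $(*)$ and Lemma 2.2(b), none of these discs contains $\Sigma_L$. Together with $\Sigma_L$ they therefore make up a whole component of $X$.

The component of $U_N$ containing $\Sigma_{L+N}$ then consists of $\Sigma_{L+N}$ and one finite cover of such a disc along each boundary curve. It has finite degree, contrary to Lemma 2.2(a).

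**Step 6. A Levy cycle.** Let $\alpha_L$ be an essential boundary curve of $\Sigma_L$, and put $\alpha_j=f^{L-j}(\alpha_L)$. All these curves are essential by Lemma 2.2(b). Some boundary curve of $\Sigma_k$ covers $\alpha_L$, so Step 4 gives
$$\deg(f^L:\alpha_L\to\alpha_0)\le e_0.\tag{5}$$

The curve $\alpha_0$ is the image under $\iota_n$ of a horocycle in a cusp of $Z$. It is therefore the core of annuli in $X^0_{t_n}$ whose moduli tend to infinity. Lifting these annuli and using (5) gives $\operatorname{Ext}_{X^j_{t_n}}\alpha_j\to0$. By (3), $\ell_{q_{t_n}}(\alpha_j)\to0$ for $0\le j\le L$.

On the other hand, fix a closed collar of that horocycle on which $q_\infty$ has no zero. A curve having positive intersection number with $\alpha_0$ must cross the image of this collar. Its $q_{t_n}$-length is then bounded below independently of $n$. So for large $n$ we have $i(\alpha_0,\alpha_j)=0$ for all $j$.

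Fix such an $n$. Lifting under $f^l$ gives $i(\alpha_l,\alpha_{l+j})=0$. Thus the classes of $\alpha_0,\dots,\alpha_L$ form a multicurve, which has at most $\xi$ members.

By (5), fewer than $e_0$ of the $L=\xi e_0$ maps $\alpha_{j+1}\to\alpha_j$ have degree greater than one. Hence $\xi$ consecutive maps have degree one. Two of the $\xi+1$ curves they involve are homotopic. This gives a cycle of degree one lifts within a multicurve, and so a matrix of spectral radius at least $1$. It contradicts the standing assumption. ∎

## 6. Vertical cylinders give an obstruction

By Proposition 5.2 and $E>0$, the differential $q$ has vertical cylinders. Let $\Gamma$ be the set of their core classes. Denote the cylinders by $B_\beta$, $\beta\in\Gamma$, and let $w_0$ be their least width. In this section widths and moduli refer to time zero unless stated otherwise.

Fix $k\ge L+N$ and let $A$ be a component of $f^{-k}(B_\beta)$. In the natural coordinates of $Q_0$ it is a strip $I\times\mathbb R$ or an annulus $I\times(\mathbb R/h_A\mathbb Z)$, where $I$ is an interval.

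**Lemma 6.1.** *The function $\rho$ is almost everywhere equal to a constant $\rho_A$ on $A$. If $\rho_A>0$, then $A$ is an annulus whose core belongs to $\Gamma$, and $h_A\sqrt{\rho_A}\le E/w_0$.*

*Proof.* The function $F_t$ is holomorphic in $\zeta=e^{2t}x+iy$, so $\partial_yF_t=ie^{-2t}\partial_xF_t$. Passing to the limit gives $\partial_y\rho=0$ as a distribution. On a strip, integrability forces $\rho=0$. On an annulus, the mean of $F_t$ over a vertical circle is independent of $x$ by Cauchy's theorem. Hence $\rho$ is constant.

Suppose that $\rho_A>0$. In the coordinate $\zeta$ we have $r_t=e^{-4t}F_t\,d\zeta^2$, and the integral of $|F_t-\rho_A|$ with respect to $\zeta$-area is $o(e^{2t})$. The annulus contains at least a constant times $e^{2t}$ disjoint subannuli of $\zeta$-width one. So we can choose one for each $t$ on which the integral tends to zero. After translating $\zeta$, we have $F_t\to\rho_A$ locally uniformly there.

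On the universal cover of this subannulus, the primitive $\int\sqrt{F_t}\,d\zeta$ converges to $\sqrt{\rho_A}\,\zeta$, and its period converges to $ih_A\sqrt{\rho_A}$. Join the image of a point on the middle circle to its translate by the period. For large $t$ this straight segment gives a simple closed regular $r_t$-geodesic, in the core class $\alpha$ of $A$, of length
$$e^{-2t}\big(h_A\sqrt{\rho_A}+o(1)\big).$$

By (F1), $\alpha$ is essential. The length tends to zero, so $i(G,\alpha)=0$, and the geodesic is vertical. Thus $\alpha$ is a closed curve component of $G$, that is, $\alpha\in\Gamma$. Its maximal $r_t$-cylinder has width at least $w_0$ and area at most $\|r_t\|\le e^{-2t}E$. This gives the inequality. ∎

The area of an annulus $A$ is $h_A^2\operatorname{Mod}A$. Proposition 5.2 and Lemma 6.1 give
$$E=\sum_{\rho_A>0}\rho_Ah_A^2\operatorname{Mod}A\le\frac{E^2}{w_0^2}\sum_{\rho_A>0}\operatorname{Mod}A.$$
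Let $M^{(k)}$ be the Thurston matrix of $f^k$ on $\Gamma$. Since $E\le C$,
$$\sum_{\alpha,\beta\in\Gamma}M^{(k)}(\alpha,\beta)\operatorname{Mod}B_\beta\ \ge\ \frac{w_0^2}{C}\qquad(k\ge L+N).\tag{6}$$
The right side does not depend on $k$.

Let $\Lambda$ be the set of classes of essential lifts of curves of $\Gamma$ under all $f^j$, $j\ge0$. If $\alpha$ is such a lift under $f^j$, the lifted cylinder has modulus tending to infinity in $X^j_t$. By (2) and (E2), $i(G,\alpha)=0$. So $\alpha$ has zero intersection with every curve of $\Gamma$.

Now take essential lifts $\alpha,\alpha'$ at depths $l\le j$. Then $f^l(\alpha)\in\Gamma$, and $f^l(\alpha')\in\Lambda$ by Lemma 2.2(b). These images have zero intersection, and therefore so do $\alpha$ and $\alpha'$. Hence $\Lambda$ is a multicurve.

It contains the class of every essential lift of its members, and essential lifts have essential images. So the matrix of $f^k$ on $\Lambda$ is $M_\Lambda^k$. By (6) these powers do not tend to zero, so $\Lambda$ is a Thurston obstruction.

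This contradicts the standing assumption and proves Theorem C(1) for borderless surfaces.

## 7. Surfaces with border

Let $f:U\to R$ be nonclassical and unobstructed, where $R$ has a border. Remove a thin collar of the border to obtain a subsurface $R_0\supset U$.

**An auxiliary partial covering.** Attach a thrice-punctured disc to each border circle of $R$, obtaining a borderless surface $X\supset R$. For each component of $R$, take the covering of the corresponding component of $X$ associated with its fundamental group. Denote the union of these coverings by $p:\tilde X\to X$.

The inclusion of $R_0$ lifts to an embedding into $\tilde X$. Its complement consists of one annulus of finite modulus for each border circle. So this embedding extends to a quasiconformal homeomorphism $\theta:R\to\tilde X$. Put
$$\hat f=p\circ\theta\circ f:U\to X.$$
This is a partial covering of $X$, and $\hat f=f$ on $f^{-1}(R_0)$. It is nonclassical, since a classical cycle could involve only borderless components of $R$, where nothing has changed.

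**The map $\hat f$ has no obstruction.** The projection $p$ is injective on the union of the closed geodesics of $\tilde X$. For a disc or once-punctured disc of $R$ this union is empty, and for an annulus it is a single simple geodesic. In the other cases the border curves are essential and pairwise nonhomotopic in $X$. Then $p$ embeds the convex core as the subsurface bounded by their geodesic representatives.

So a simple closed geodesic $\gamma\subset X$ has at most one lift $\gamma^\flat\subset R$ under $p\theta$. When it exists, this lift has degree one and is homotopic to $\gamma$ in $X$. The $\hat f$-lifts of $\gamma$ are exactly the $f$-lifts of $\gamma^\flat$, with the same degrees. Moreover, a curve in $R$ is homotopic in $X$ to $\gamma$ exactly when $\gamma^\flat$ exists and the curve is homotopic to $\gamma^\flat$ in $R$.

It follows that every Thurston matrix of $\hat f$ is a Thurston matrix of $f$, possibly empty, with zero rows and columns added.

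**Returning to $f$.** By the borderless case, the pullback $\hat\sigma$ of $\hat f$, with coefficient zero off $U$, has a fixed point $[\mu]$. Put $\nu=\hat\sigma\mu$. By Lemma 2.1, the conformal map $X_\mu\to X_\nu$ lifts to a conformal map
$$h:X_\nu\to X_{\hat\sigma\nu}$$
that is homotopic to the identity relative to $X\setminus U$. The map $g=f\circ h:U\to R$ is quasiregular. It preserves $\nu$ on $g^{-1}(R_0)$, and in particular on $g^{-1}(U)$.

We finish by the usual quasiconformal surgery, as in [CT]. Define
$$\nu'=(g^n)^*\omega\ \text{ on }g^{-n}(R\setminus U)\quad(n\ge0),$$
and put $\nu'=\nu$ at points whose orbits stay in $U$. Along an orbit that leaves $U$, every step except the last preserves $\nu$. Hence $\|\nu'\|_\infty<1$.

By construction $g^*\nu'=\nu'$ on $U$, and $\nu'=\omega$ off $U$. Therefore $h^*(\sigma\nu')=\nu'$ almost everywhere on $R$. So $h:R_{\nu'}\to R_{\sigma\nu'}$ is conformal and $[\nu']$ is fixed by $\sigma$. This completes the proof of Theorem C(1). ∎

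## 8. The remaining proofs

### Proof of Theorem C(3)

Take an obstruction $\Gamma$ with weights $u$ as in §3. Put $\varphi_n=\varphi_{\sigma^n\mu}$. By (1), $\|\varphi_n\|$ is nondecreasing.

Suppose that the surfaces $R_{\sigma^n\mu}$ stay in a compact subset of moduli space along a subsequence. The moduli of their essential annuli are then bounded. So $\|\varphi_n\|$ is bounded, and $\|\varphi_{n+1}\|-\|\varphi_n\|\to0$.

Along a further subsequence, the cylinder of $\varphi_n$ of largest area has a fixed class $\beta$. Its circumference is $\sqrt{u_\beta}$ and its width is bounded below, so it contains a flat disc of fixed radius. The inequality defining $u$ shows that $\beta$ has a lift in some class $\alpha\in\Gamma$, of some degree $e$. Let $A_n$ be the corresponding lifted annulus.

Write $\varphi_{n+1}=\Phi_n f^*\varphi_n$ on $A_n$, and put $\kappa=\sqrt{u_\alpha}/(e\sqrt{u_\beta})$. The mean of $|\Phi_n|^{1/2}$ on each core circle is at least $\kappa$. Together with (1), this gives
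$$\int_{A_n}\big(|\Phi_n|^{1/2}-\kappa\big)^2|f^*\varphi_n|\ \le\ \int_{A_n}|\varphi_{n+1}|-u_\alpha\operatorname{Mod}A_n\ \le\ \|\varphi_{n+1}\|-\|\varphi_n\|\to0 .$$
On a lift of the flat disc, a subsequence of the holomorphic functions $\Phi_n$ therefore converges to a constant of modulus $\kappa^2$.

Apply Lemma 5.1. Since the surfaces stay in a compact subset of moduli space, $\iota_nW$ is a deformation retract of $R$. So some component of $U$ has finite degree. This contradicts Lemma 2.2(a) with $N=1$. ∎

### Proof of Theorem A

Put $X=S^2\setminus P$ and $U=f^{-1}(X)$. Then $U\subset X$, because $f(P\cap\Omega)\subset P$.

A realization restricts to a holomorphic partial covering with the same Thurston matrices. It is nonclassical because its degree is infinite. Proposition 3.1 gives necessity.

For sufficiency, conjugate $f$ so that $f=h\circ g_0$, with $g_0$ holomorphic and $h$ a homeomorphism of $\widehat{\mathbb C}$. Isotope $h$ to a diffeomorphism relative to $h^{-1}(P)$. This changes neither the realizations nor the obstructions, so we may assume that $f$ is quasiregular.

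Theorem C, with $\omega=0$, gives a fixed point $[\mu]$. Thus there are quasiconformal homeomorphisms $\phi,\psi$ with coefficients $\mu,\sigma\mu$ that are isotopic relative to $P$. The map $\phi f\psi^{-1}$ is holomorphic on $\psi(U)$. The set $\Omega\setminus U$ is discrete in $\Omega$, so the map is holomorphic on all of $\psi(\Omega)$.

Finally, suppose that $S^2\setminus\Omega$ is countable. Then the closed set $S^2\setminus U$ is countable too. Given a realization $g=\phi f\psi^{-1}$, an isotopy of $\phi$ relative to $P$ lifts to an isotopy of $\psi|U$ with $g$ unchanged. It extends to the sphere, which is the end compactification of $U$, and is stationary on the ends.

We may therefore take $\phi$ quasiconformal. Then $\psi$ is quasiconformal as well, because countable closed sets are removable. So $\phi$ represents the unique fixed point of $\sigma$.

For two realizations, a Möbius conjugation and another isotopy give $\phi_1=\phi_2$. Then $\psi_2\psi_1^{-1}$ is conformal and fixes at least three points. It is the identity, and $g_1=g_2$. ∎

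### Proof of Theorem B

The set $U=f^{-1}(R)$ lies in $R$. It avoids a neighbourhood of $D$, because $f(D)\subset\operatorname{int}D$. Every component of $R$ has a border. So $f:U\to R$ is a nonclassical partial covering, and Proposition 3.1 gives necessity.

For sufficiency, let $\omega$ be the Beltrami coefficient of $f$ on $(R\cap\Omega)\setminus U$, and zero on $R\setminus\Omega$. Theorem C gives a coefficient $\mu$ and a conformal map $h:R_\mu\to R_{\sigma\mu}$ homotopic to the identity relative to the border.

Extend $\mu$ and $\sigma\mu$ by zero on $D$. Then $\sigma\mu=f^*\mu$ almost everywhere on $\Omega$. Extend $h$ by the identity on $P\cup D$. It is quasiconformal because $\partial D$ is analytic, and it is isotopic to the identity relative to $P\cup D$.

Let $\psi$ solve the Beltrami equation for $\sigma\mu$, and put $\phi=\psi h$. Then $\phi$ has coefficient $\mu$. Both maps are conformal in $\operatorname{int}D$, they are isotopic relative to $P\cup D$, and $\phi f\psi^{-1}$ is holomorphic. ∎
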